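\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,mathrsfs}
\usepackage[margin=0.8in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sz}[1]{\llbracket#1\rrbracket}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\nm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\cof}{cof}
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

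\title[Overhanging roll waves]{Overhanging gravity-capillary roll wave solutions to the inclined free boundary Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q30, 35R35, 35C07; Secondary 35B32, 76D33, 76D45}
\keywords{roll waves, overhanging waves, hydraulic jumps, free boundary Navier-Stokes, global bifurcation}

\begin{document}

\begin{abstract}
We prove that a layer of viscous fluid flowing down an incline can carry steady periodic waves that overhang. The fluid obeys the two-dimensional free boundary Navier-Stokes equations with surface tension and Navier slip, and gravity is the only applied force. When the relative flux, the slope, and the bed friction are small, we find a connected family of smooth roll waves that starts at a flat film and reaches waves whose surface is embedded but is not a graph. Overhanging hydraulic jumps on a level bed arise as limits. At arbitrary Reynolds number, the corresponding families either overturn or attain any prescribed ratio of crest height to trough height. The proof rests on a priori estimates that hold for every graph, with no bound on its slope, and on a force balance that no graph can satisfy once the front is strong enough.
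\end{abstract}
\maketitle

\section{Introduction}

A thin layer of liquid running down a slope tends to form roll waves: periodic trains with long gentle backs and short steep fronts. Depth-averaged models replace each front by a shock or a viscous shock profile, and so they cannot tell whether a front leans over. We study this question for the equations from which those models are derived. We show that the free boundary Navier-Stokes system has smooth steady roll waves whose surface is not a graph over the bed, and that these are connected to the flat film through a family of roll waves. To our knowledge, this is the first proof that gravity alone can sustain an overhanging traveling wave on top of a viscous layer.

\subsection{The inclined Navier-Stokes equations, traveling formulation}

Consider a two-dimensional incompressible fluid with density $\varrho>0$, viscosity $\mu>0$, and surface tension $\sigma>0$. It lies on the bed $\{y=0\}$, which is inclined at an angle $\vartheta$ so that $-e_1$ points downhill. Gravity has strength $\mathsf g$, and the bed obeys the Navier slip law with friction coefficient $\mathsf a$. We look for flows that are steady in a frame moving downhill at constant speed and that have volume flux $\mathsf q>0$ in this frame. Taking $\mu\mathsf q/\sigma$ and $\sigma/\mu$ as the units of length and velocity leaves the parameters
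\begin{equation}\label{parameters}
\rho=\frac{\varrho\mathsf q}{\mu},\qquad g=\frac{\varrho\mathsf g\mu^2\mathsf q^2}{\sigma^3},\qquad \kappa=g\sin\vartheta,\qquad \alpha=\frac{\mathsf a\mathsf q}{\sigma}.
\end{equation}
Here $\rho$ is the Reynolds number of the flow relative to the wave and $g$ is a Bond number. We write $g_\kappa=\sqrt{g^2-\kappa^2}$.

Let $\Omega$ be the fluid domain and $\Gamma$ its free surface, with arclength $s$, unit tangent $\bt$, and outward normal $\bn$. The relative velocity $u$ and the pressure $p$ of a wave with speed $\gamma$ satisfy
\begin{equation}\label{NS}
\begin{cases}
\rho\,u\cdot\nabla u-\nabla\cdot\Sigma=-\kappa e_1-g_\kappa e_2,\quad \nabla\cdot u=0&\text{in }\Omega,\\
u\cdot\bn=0,\quad \Sigma\bn=\pd_s\bt&\text{on }\Gamma,\\
u_2=0,\quad \pd_2u_1=\alpha(u_1-\gamma)&\text{on }\{y=0\},
\end{cases}
\end{equation}
where $\Sigma=-pI+2\D u$ and $\D u=\frac12(\nabla u+\nabla u^{\mathrm t})$. Since the flux is one, $u=(\psi_y,-\psi_x)$ for a stream function with $\psi=0$ on the bed and $\psi=1$ on $\Gamma$.

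The flat film of depth $d>0$ is the solution
\begin{equation}\label{flat}
u=\mathsf U_d(y)e_1,\qquad \mathsf U_d(y)=\frac1d+\kappa\Big(\frac{(y-d)^2}2-\frac{d^2}6\Big),\qquad p=g_\kappa(d-y),\qquad \gamma=\mathsf U_d(0)+\frac{\kappa d}{\alpha}.
\end{equation}
We use the last formula to parametrize the wave speed by $d$, also for solutions that are not flat. The slip condition then reads
\begin{equation}\label{bed}
\pd_2u_1=-\kappa d+\alpha(u_1-\mathsf U_d(0))\quad\text{on }\{y=0\}.
\end{equation}
This makes sense for $\alpha=0$ as well, and we always understand~\eqref{NS} in this form.

\subsection{Survey of previous work}

The theory of roll waves began with shallow water models. Jeffreys~\cite{Jef} found the instability of uniform flow, Dressler~\cite{Dre} constructed discontinuous roll waves, and Needham and Merkin~\cite{NM} studied viscous ones. H\"arterich~\cite{Har} related the two kinds through canard cycles, and we refer to~\cite{BJNRZ} for the stability theory. Our starting point is the work of Stevenson~\cite{Ste}, who constructed small roll waves depending on two horizontal variables for the shallow water system that arises from the Navier-Stokes equations with Navier slip. That paper asks whether such waves continue to large amplitude and which other fluid models have them.

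For the Navier-Stokes equations, the linear instability of the flat film goes back to Benjamin~\cite{Ben} and Yih~\cite{Yih}, and the associated Hopf bifurcation was studied by Nishida, Teramoto, and Yoshihara~\cite{NTY}. Traveling waves generated by applied forces were constructed by Leoni and Tice~\cite{LT}, on an incline by Koganemaru and Tice~\cite{KT}, and at large amplitude by Banihashemi and Nguyen~\cite{BN}. Stevenson and Tice~\cite{ST} constructed shallow bores for~\eqref{NS}, driven by gravity alone. All of these waves are graphs.

The closest work to ours is that of Abraham and Wheeler~\cite{AW}. For a no-slip bed, they obtain a global curve of roll waves in a conformal formulation that permits overturning. Their curve either closes into a loop or leads to the blow-up of one of several quantities, and whether it contains an overhanging wave is not decided. We adopt their choice of unknowns and their use of elliptic systems.

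The same gap between permitting and proving overhang was a long-standing difficulty for inviscid gravity waves; see Constantin, Strauss, and V\u{a}rv\u{a}ruc\u{a}~\cite{CSV}. Overhanging capillary waves are explicit~\cite{Cra}, and overhanging gravity waves with constant vorticity were obtained from explicit limiting solutions by Hur and Wheeler~\cite{HW} and by D\'avila, del Pino, Musso, and Wheeler~\cite{DPMW}. Overturning along global branches is the subject of recent work by Chen, Walsh, and Wheeler~\cite{CWW} on internal bores and by Cadiot and Haziot~\cite{CH} on periodic waves. Our argument uses no explicit overhanging solution, symmetry, or monotonicity of the profile.

\subsection{Main results and discussion}

We identify $\R^2$ with $\C$ and describe $\Omega$ by a holomorphic map $z=x+\ii y$ of the variable $w=X+\ii Y\in\R\times[0,1]$. The unknown is the triple $\Phi=(\psi,p,y)$ of functions of $w$. We call $\Phi$ \emph{admissible} if $\psi=y=0$ on $\{Y=0\}$, $\psi=1$ on $\{Y=1\}$, $y$ is harmonic, the function $z'=y_Y+\ii y_X$ is positive on $\{Y=0\}$, and
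\begin{equation}
\sz\Phi=\sup_{X\in\R}\max\Big\{\nm\Phi_X,\ \max_{0\le Y\le1}|z'(X+\ii Y)|^{-1}\Big\}<\infty.
\end{equation}
Here $\nm\cdot_X$ is the norm of $C^{3,1/2}\times C^{1,1/2}\times C^{3,1/2}$ on $[X-1,X+1]\times[0,1]$. A \emph{solution} is an admissible triple that satisfies~\eqref{NS} after pulling back by $z$. It is \emph{embedded} if $z$ is injective on the closed strip. In that case it is a classical solution in a domain whose surface touches neither itself nor the bed. The flat film~\eqref{flat}, with $y=dY$, is denoted by $\Phi_d$. Periodic solutions are compared after rescaling their period $\ell$ in $X$ to one.

Let $\theta=\arg z'$ be the branch vanishing on the bed, so that $\bt=e^{\ii\theta}$ on $\Gamma$. By the maximum principle
\begin{equation}
\Theta=\sup|\theta|
\end{equation}
is the greatest inclination of the surface relative to the bed. The solution \emph{overhangs} if $\Theta>\pi/2$. Then $x$ strictly decreases along some arc of $\Gamma$, so $\Gamma$ is not a graph.

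\begin{mainthm}[Existence of overhanging roll waves]\label{T1}
There is an absolute constant $\delta_0>0$ such that for all $\rho,g\in(0,\delta_0]$ there exist $\beta\in(\pi/2,\pi)$ and $\kappa_0\in(0,g)$ with the following property. For every $\kappa\in(0,\kappa_0]$ and every sufficiently small $\alpha>0$, there is a compact connected set $\mathscr C$ of triples $(\Phi,d,\ell)$ such that:
\begin{enumerate}
\item each $\Phi$ is a smooth, embedded, $\ell$-periodic solution to~\eqref{NS} with speed $\gamma=\mathsf U_d(0)+\kappa d/\alpha$;
\item $\mathscr C$ contains a flat film;
\item $\mathscr C$ contains a wave with $\Theta=\beta$, which therefore overhangs.
\end{enumerate}
\end{mainthm}

The angle $\beta$ does not depend on $\kappa$ or $\alpha$, so the overhang survives when both tend to zero.

\begin{mainthm}[Existence of overhanging hydraulic jumps]\label{T2}
Let $\rho,g,\beta$ be as in Theorem~\ref{T1} and let $\kappa=\alpha=0$. For every $\beta'\in(0,\beta]$ there is a smooth embedded solution with $\Theta=\beta'$ that converges as $X\to\pm\infty$ to uniform flows of depths $d_\pm$, where $0<d_-<d_+$.
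\end{mainthm}

Without any smallness of $\rho$ or $g$, overturning is the only obstruction to reaching large amplitude.

\begin{mainthm}[Roll waves at arbitrary Reynolds number]\label{T3}
Let $\rho,g>0$ and $N>1$. Then the conclusion of Theorem~\ref{T1} holds, with $\beta$ and $\kappa_0$ depending also on $N$, if its third item is replaced by the following: $\mathscr C$ contains a wave for which either $\Theta=\beta$ or $\max_\Gamma y>N\min_\Gamma y$.
\end{mainthm}

By~\eqref{parameters}, both $\rho$ and $g$ tend to zero with $\mathsf q$. Theorem~\ref{T1} therefore applies to every Newtonian liquid with positive surface tension. It does require a gentle and slippery bed, on which the film as a whole slides quickly. We do not treat the no-slip condition of~\cite{AW}, we obtain no explicit lower bound for $\beta-\pi/2$, and we make no claim about stability.

The mechanism is a balance of forces. The total flux of momentum through a cross section, or flow force, is nearly constant across the front of a wave. Ahead of a strong front it is carried by a thin fast jet. Behind the front it is carried by the hydrostatic pressure in a deep pool. If $\rho$ and $g$ are small, there is a long range of intermediate depths at which neither inertia nor gravity matters. Viscous stress cannot carry a large force across this whole range, since each doubling of the depth would cost a fixed amount of dissipation. What remains is surface tension, and the force it can carry is bounded. Section~\ref{S3} turns this into a proof that strong fronts cannot be graphs. It also shows that fronts which are graphs, with bounded flow force, satisfy uniform bounds on all derivatives, even if they have vertical tangents.

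It then suffices to show that the fronts become strong along a branch of periodic waves, unless the branch overturns first. Section~\ref{S2} finds the bifurcation point. In Section~\ref{S4} we show that near the critical depth every solution obeys a planar system up to small relative errors. This gives a nodal property in the spirit of Rabinowitz~\cite{Rab}: the flow force crosses its equilibrium value exactly twice per period. The nodal property bounds the period and prevents a return to the flat film. The main theorems are proved in Section~\ref{conclusions}.

\subsection{Conventions of notation and quoted results}\label{conventions}

We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. The dependence of the constants is stated in each section. The symbol $\nabla$ refers to the physical variables and $\nabla_w$ to the conformal ones.

Let $S_X=z(\{X\}\times[0,1])$, with unit normal $\nu$ pointing toward increasing $X$. The \emph{flow force} and the \emph{local depth} of an admissible triple are
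\begin{equation}
\Pi(X)=1-\cos\theta(X+\ii)+\int_{S_X}(\rho u_1u-\Sigma e_1)\cdot\nu,\qquad \fh(X)=\frac1{z'(X)}\int_0^1|z'(X+\ii Y)|^2\dd Y.
\end{equation}
Let $\xi=x(X,0)$ be the position along the bed. For a solution with $\alpha=0$, the divergence theorem gives
\begin{equation}\label{balance}
\frac{\mathrm d\Pi}{\mathrm d\xi}=\kappa(d-\fh).
\end{equation}
The film $\Phi_d$ has $\fh=d$ and $\Pi=P_\kappa(d)$, where
\begin{equation}
P_\kappa(d)=\frac\rho d+\frac{g_\kappa d^2}2+\frac{\rho\kappa^2d^5}{45}.
\end{equation}
The function $P_0$ is strictly convex. It has its minimum at the critical depth $d_\star=(\rho/g)^{1/3}$, where $P_0''(d_\star)=3g$. We set
\begin{equation}\label{constants}
\Pi_\star=P_0(d_\star),\qquad c_\star=\frac4{d_\star},\qquad \omega=\frac{2\sqrt{c_\star}}{3g},\qquad m=\frac{d-d_\star}{\omega\sqrt\kappa}\quad(\kappa>0),
\end{equation}
and we let $\Phi_\star$ be the film with $\kappa=0$ and $d=d_\star$.

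Besides the Schauder theory of elliptic systems~\cite{ADN}, we quote the following results.
\begin{enumerate}
\item[(Q1)] For an $X$-independent elliptic boundary value problem on the strip, each region $|\re\lambda|\le C$ contains only finitely many \emph{exponents}, that is, numbers $\lambda$ for which there is a nonzero solution $e^{\lambda X}W(Y)$. If $0$ is the only exponent with $|\re\lambda|\le2\lambda_0$, then every solution of size $O(e^{\lambda_0|X|})$ is a polynomial in $X$. See~\cite[Chapter 3]{NP}.
\item[(Q2)] On a bounded John domain, the Korn and Ne\v{c}as inequalities
\[
\nm{\nabla f-\operatorname{mean}(\nabla f-\D f)}_{L^2}\lesssim\nm{\D f}_{L^2},\qquad \nm{q-\operatorname{mean}q}_{L^2}\lesssim\nm G_{L^2}\quad\text{if }\nabla q=\nabla\cdot G,
\]
hold with constants depending only on the John constant. They follow from the solvability of the divergence equation proved in~\cite{ADM}.
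\item[(Q3)] A smooth Fredholm map is proper on all sufficiently small closed balls about a given point, and the regular values of its restriction to such a ball are open and dense~\cite{Sma}.
\end{enumerate}

\section{Linear Analysis}\label{S2}

Let $\mathbb F_\alpha(\Phi,d)$ collect the momentum equations, the two stress conditions on $\Gamma$, and~\eqref{bed}. This is a smooth map from admissible triples to $(C^{0,1/2})^2\times(C^{1,1/2})^3$. We denote its derivative in $\Phi$ by $L$. It acts on triples $W=(\dot\psi,\dot p,\dot y)$ such that $\dot\psi=0$ on both boundaries and $\dot y$ is harmonic and vanishes on the bed.

\subsection{Ellipticity}

\begin{prop}[Ellipticity and regularity]\label{elliptic}
At every admissible $\Phi$, the operator $L$ is elliptic in the sense of~\cite{ADN} and satisfies the complementing condition. Moreover, the following hold.
\begin{enumerate}
\item Solutions are smooth. All their derivatives are bounded in terms of $\sz\Phi$, uniformly for bounded $\rho,g,\kappa,\alpha\ge0$ and for $d$ in compact subsets of $(0,\infty)$. These estimates are local.
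\item If $\Phi$ is $\ell$-periodic, then $L$ is Fredholm of index zero on $\ell$-periodic triples.
\end{enumerate}
\end{prop}

\begin{proof}
Give $(\dot\psi,\dot p,\dot y)$ the orders $(3,1,3)$ and freeze the coefficients at a point. Let $\dot z$ be holomorphic with imaginary part $\dot y$. To top order, the variation of the velocity is the field $v$ with stream function $\dot\psi-\nabla\psi\cdot\dot z$, and $(v,\dot p)$ solves the Stokes equations. Together with $\Delta\dot y=0$, this gives a block triangular symbol whose determinant is a nonzero multiple of the sixth power of the modulus of the frequency.

Now consider a decaying half-plane solution of the frozen problem with tangential frequency $k\ne0$. At the bed we get $\dot y=0$, and $v$ satisfies the free slip conditions, so the solution vanishes by the energy identity. At the surface $u=U\bt$ for some real $U$, because $\psi$ is constant there. With $\eta=\dot z\cdot\bn$, the boundary conditions say that $v\cdot\bn=\ii kU\eta$ and that the traction of $(v,\dot p)$ is $-k^2\eta\bn$. The boundary work is purely imaginary, so $v=0$ and $\dot p=0$. Hence $\eta=0$ and $\dot z=0$. This is the complementing condition.

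The first item follows by applying the Schauder estimates to difference quotients in $X$, solving the equations for $\psi_{YYY}$, $p_Y$, and $y_{YY}$, and iterating.

For the second item, $L$ is semi-Fredholm by the Schauder estimates. Replace $z'$ by $(z')^t$ with $0\le t\le1$, and deform $\psi$, $p$, $\kappa$, and $\alpha$ linearly. This connects $L$, through operators of the same kind, to the linearization at a uniform flow. There each Fourier mode gives a boundary value problem for ordinary differential equations with as many conditions as its order. Each mode thus has index zero, and all high modes are invertible.
\end{proof}

\subsection{Analysis of the kernel}

Let $\alpha=0$ and $\Phi=\Phi_d$, and use the variables $(x,y)=(dX,dY)$. Put $f=\dot\psi-\mathsf U_d\dot y$, $v=(f_y,-f_x)$, $q=\dot p+g_\kappa\dot y$, and $\eta=\dot y|_{Y=1}$. Then $LW=0$ becomes
\begin{equation}\label{linear}
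\begin{cases}
\rho(\mathsf U_d\pd_1v+v_2\mathsf U_d'e_1)-\Delta v+\nabla q=0&\text{for }0<y<d,\\
f=f_{yy}=0&\text{at }y=0,\\
f=-\mathsf U_d\eta,\quad f_{yy}-f_{xx}=-\kappa\eta,\quad q-2\pd_2v_2=g_\kappa\eta-\eta_{xx}&\text{at }y=d.
\end{cases}
\end{equation}
Suppose that $\eta=e^{\lambda x}$ and $f=\phi(y)e^{\lambda x}$. Eliminating $q$ and omitting the last boundary condition, we find
\begin{gather*}
(\pd_y^2+\lambda^2)^2\phi=\rho\lambda\big(\mathsf U_d(\pd_y^2+\lambda^2)\phi-\kappa\phi\big),\\
\phi(0)=\phi''(0)=0,\qquad \phi(d)=-\mathsf U_d(d),\qquad \phi''(d)-\lambda^2\phi(d)=-\kappa.
\end{gather*}
This problem is uniquely solvable at $\lambda=\kappa=0$. Hence it has a unique solution, analytic in the parameters, for $(\lambda,d,\kappa)$ near $(0,d_\star,0)$. The $x$-derivative of the omitted condition is $\mathcal D=0$, where
\[
\mathcal D(\lambda,d,\kappa)=d\big[\lambda\big(g_\kappa-\lambda^2-2\lambda\phi'\big)-\phi'''-\lambda^2\phi'+\rho\lambda\mathsf U_d\phi'\big]_{y=d}.
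\]
At $\lambda=0$ we have $\phi'''=-\kappa/d$. At $\kappa=0$ we have $\phi=-y/d^2+O(\lambda^2)$ and $\phi'''=-\lambda^2/d^2+O(\lambda^3)$. Therefore
\begin{equation}\label{dispersion}
\mathcal D=\kappa+P_0'(d)\lambda+\frac4d\lambda^2+O(|\lambda|^3+|\kappa\lambda|).
\end{equation}
We write $\dot\fh$ and $\dot\Pi$ for the linearizations of $\fh$ and $\Pi$. Note that $\dot\fh=2\eta-\dot y_Y|_{Y=0}$.

\begin{prop}[The kernel at the critical flow]\label{critical}
Let $L_\star$ be the linearization at $\Phi_\star$ with $\kappa=\alpha=0$. Its only imaginary exponent is $0$, and there is $\lambda_0>0$ with the following property. If $L_\star W=0$ and $\nm W_X\lesssim e^{\lambda_0|X|}$, then $W$ is a polynomial in $X$ with $\eta=\eta_0+\eta_1x$. It is determined by $(\eta_0,\eta_1)$, and it satisfies $\dot\fh=\eta$ and $\dot\Pi=c_\star\eta_1$.
\end{prop}

\begin{proof}
If $\lambda\ne0$ is imaginary, the boundary work in the energy identity for~\eqref{linear} is again purely imaginary. So $\D v=0$, and the solution vanishes. By (Q1), $W$ is a polynomial if $\lambda_0$ is small. The unique solvability above, applied to successive coefficients, gives $f=\phi|_{\lambda=\pd_x}\eta$ and $\mathcal D(\pd_x,d_\star,0)\eta=0$. By~\eqref{dispersion}, $\eta$ is affine. Then
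\[
f=-y\eta/d_\star^2,\qquad q=g\eta+2\eta_1/d_\star^2,\qquad \dot y=Y\eta,
\]
so $\dot\fh=\eta$. The momentum flux of $\Phi_\star$ is divergence free and tangent to both boundaries, so we may compute $\dot\Pi$ on vertical sections. This gives $\dot\Pi=P_0'(d_\star)\eta+4\eta_1/d_\star=c_\star\eta_1$.
\end{proof}

\begin{prop}[The neutral mode]\label{neutral}
For small $\kappa>0$ there is exactly one pair $(d,k)$ with $|m|\le1$ and $k\ge0$ for which~\eqref{linear} has a nonzero solution proportional to $e^{\ii kx}$. This solution is unique up to a factor, $k>0$, and $m\to0$ as $\kappa\to0$. The real Jacobian of $(d,k)\mapsto\mathcal D(\ii k,d,\kappa)$ does not vanish at this pair.
\end{prop}

\begin{proof}
Such $k$ are bounded by the Schauder estimates. By Proposition~\ref{critical} they tend to zero with $\kappa$, so they are the small roots of $\mathcal D(\ii k,d,\kappa)=0$. The real part of~\eqref{dispersion} shows that $\tilde k=k/\sqrt\kappa$ tends to $c_\star^{-1/2}$. In the variables $(m,\tilde k)$, the function $\mathcal D/\kappa$ converges locally in $C^1$ to $1+3\ii g\omega m\tilde k-c_\star\tilde k^2$. The only zero of this limit with $\tilde k\ge0$ is $(0,c_\star^{-1/2})$, and it is nondegenerate.
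\end{proof}

\subsection{Synthesis of linear analysis}

To remove the flat films and the translation symmetry, we write $\Phi=\Phi_d+aW$, with $W$ of period $\ell$, and define
\begin{equation}\label{Fdef}
\fb=\frac{\Pi-P_\kappa(d)}a,\qquad F_\alpha(W,d,\ell,a)=\Big(\frac{\mathbb F_\alpha(\Phi,d)}a,\ \frac{\fh(0)-d}a-1,\ \fb(0)\Big).
\end{equation}
The numerators vanish at $a=0$. Hence, after rescaling the period to one, both $F_\alpha$ and $\fb\in C^1$ depend smoothly on all variables across $a=0$. By Proposition~\ref{elliptic}, $F_\alpha$ is Fredholm of index one.

\begin{thm}[The bifurcation point]\label{hopf}
Let $\kappa>0$ be small. At every zero of $F_0$ with $a=0$ and $|m|\le1$, the function $\fb$ is a nonzero sinusoid. There is exactly one such zero, denoted by $\mathfrak o$, at which $\fb$ vanishes exactly twice per period. The derivative of $F_0$ with respect to $(W,d,\ell)$ is invertible at $\mathfrak o$.
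\end{thm}

\begin{proof}
At $a=0$ the equations are $LW=0$, $\dot\fh(0)=1$, and $\dot\Pi(0)=0$. So $W$ is a real neutral mode and $\ell$ is a multiple of $2\pi/(kd)$. For this mode $\dot\fh=(2-kd/\sinh kd)\eta$, and $\pd_x\dot\Pi=-\kappa\dot\fh$ by~\eqref{balance}. Thus the two scalar conditions determine $W$, and $\fb=\dot\Pi$ is a nonzero sinusoid. It has two zeros per period exactly when $\ell=2\pi/(kd)$.

The derivative has index zero. Let $(W_1,d_1,\ell_1)$ be in its kernel. Then $W+\ep W_1$ solves~\eqref{linear}, with depth $d+\ep d_1$ and period $\ell+\ep\ell_1$, up to an error $O(\ep^2)$. Taking the first Fourier mode shows that $\mathcal D=O(\ep^2)$ at the corresponding depth and wavenumber. By Proposition~\ref{neutral}, $d_1=\ell_1=0$. Then $W_1$ is a neutral mode with $\dot\fh(0)=\dot\Pi(0)=0$, so it vanishes.
\end{proof}

\section{Analysis of Hydraulic Jumps}\label{S3}

We call a solution with $\kappa=\alpha=0$ a \emph{level solution}. By Proposition~\ref{elliptic}, any sequence of solutions with $\sz{\Phi_n}$ bounded, $d_n\to d_\star$, and $\kappa_n,\alpha_n\to0$ has a subsequence that converges in $C^\infty_{\mathrm{loc}}$ to a level solution. This is how the results of this section will be used.

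\subsection{Classification and embeddedness}

For a level solution $\Pi$ is constant. With $\fp=p+gy$, the energy flux
\[
\cB(X)=\int_{S_X}\Big(\frac\rho2|u|^2u+\fp u-2(\D u)u\Big)\cdot\nu
\]
decreases between any two sections by the dissipation $2\int|\D u|^2$ between them. Since $\cB$ is bounded, the total dissipation $E$ is finite. The next lemma is the classical relation between momentum and energy across a bore~\cite{Ray}.

\begin{lem}[Classification of level solutions]\label{classification}
Every level solution has $\Pi\ge\Pi_\star$ and $\cB>0$. It is either a uniform flow or a \emph{jump}, meaning that $\Pi>\Pi_\star$ and that it converges to $\Phi_{d_\pm}$ as $X\to\pm\infty$, where $d_-<d_\star<d_+$ are the roots of $P_0=\Pi$. For a jump, $E\le\Pi^2/(2\rho)$.
\end{lem}

\begin{proof}
If $\D u=0$, then $u$ is a rigid motion tangent to the bed, so it is constant. The level set $\{\psi=1\}$ is then flat, and the solution is some $\Phi_d$, with $\Pi=P_0(d)$ and $\cB=\rho/(2d^2)+gd$. Since $E<\infty$, this applies to every limit of translates as $X\to\pm\infty$. If $P_0(d_-)=P_0(d_+)$ with $d_-<d_+$, then the value of $\cB$ at $d_-$ exceeds its value at $d_+$ by $g(d_+-d_-)^3/(4d_-d_+)$. The classification follows because $\cB$ is nonincreasing. Finally, $E\le\rho/(2d_-^2)$ and $\rho/d_-\le\Pi$.
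\end{proof}

\begin{lem}[Embeddedness]\label{embedded}
For each $K$ there is $\beta>\pi/2$ such that $z$ is injective for every admissible triple with $\sz\Phi\le K$ and $\Theta\le\beta$.
\end{lem}

\begin{proof}
First let $\Theta\le\pi/2$, so that $\re z'>0$ for $Y<1$. The mean of $z'$ over a segment has positive real part, unless the segment lies in $\{Y=1\}$ and $z'$ is purely imaginary along it. In that case $z'/\ii$ has a fixed sign. Either way the mean is nonzero, so $z$ is injective.

In general, suppose that $z(w)=z(w')$ with $w\ne w'$. Then $|w-w'|$ is bounded below in terms of $K$, since $|z'|\ge1/K$ and $z''$ is bounded. It is bounded above, since $z'$ is bounded and $z'\ge1/K$ on the bed. A sequence of counterexamples with $\beta\downarrow\pi/2$ would therefore converge, after translation, to one with $\Theta\le\pi/2$.
\end{proof}

\subsection{Estimates valid for all graphs}

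In this subsection $\Phi$ is a level solution with $\Theta\le\pi/2$, and \emph{all implicit constants are absolute}. The function $x$ is nondecreasing along $\Gamma$, so up to a null set $\Omega=\{0<y<\zeta(x)\}$ for some function $\zeta$. The function $y$ increases along each section $S_X$.

Korn's inequality is not uniform over such domains, which may have tall thin spikes. However, the sections $S_X$ see little of a spike, and averaging over them gives uniform estimates.

For $j\in\Z$ let $\Omega_j=z((j,j+1)\times(0,1))$, and let $\av\cdot_j$ denote the mean over $X\in(j,j+1)$, taken at $Y=1$. Let $U_j$ and $p_j$ be the means of $u_1$ and $\fp$ over $z((j,j+1)\times(0,\frac12))$. Set
\begin{gather*}
\mathsf e_j=2\int_{\Omega_j}|\D u|^2,\qquad h_j=\av y_j,\qquad H_j=\sup_{\Omega_j}y,\\
n_j=\sqrt{\mathsf e_j}\,\big(1+\rho+\rho h_j\sqrt{\mathsf e_j}\big),\qquad M_j=\Pi-\av{1-\cos\theta}_j+\frac g2\av{y^2}_j.
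\end{gather*}

\begin{prop}[Cell estimates]\label{cell}
We have $h_{j+1}\asymp h_j$ and $|U_{j+1}-U_j|\lesssim\sqrt{\mathsf e_j+\mathsf e_{j+1}}$. Omitting the index $j$ except on $p_j$, we also have
\begin{gather}
\av{y^2}\lesssim h^2,\qquad \av{x_X}\lesssim h,\qquad |1-Uh|\lesssim h\sqrt{\mathsf e},\label{c1}\\
M=\rho U+p_jh+O(n),\label{c2}\\
\av\cB=\tfrac12\rho U^2+p_j+O\big(n(|U|+\sqrt{\mathsf e})\big),\label{c3}\\
\av\cB+\tfrac14\rho U^2\lesssim|M|(|U|+\sqrt{\mathsf e})+n\sqrt{\mathsf e},\label{c4}\\
|p_j|h\lesssim1+n+ghH.\label{c5}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1: geometry.} Reflect $z$ across the bed. On $\{|Y|<1\}$ we have $\re z'>0$, so $z$ is univalent and
\begin{equation}\label{pick}
|z''|\le\frac{2\re z'}{1-|Y|}.
\end{equation}
Tile the cell by the boxes $Q=I\times[1-2^{-k},1-2^{-k-1}]$, where $I\subset[j,j+1]$ is a dyadic interval of length $2^{-k}$. We call $k=k_Q\ge0$ the generation of $Q$. The box of generation zero is the root, and every other box has a parent $Q'$ directly beneath it. Write $R\preceq Q$ if $R$ is $Q$ or one of its ancestors. Let $r_Q$ be $2^{-k}$ times the value of $|z'|$ at the center of $Q$.

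By the Koebe distortion theorem, the sets $r_Q^{-1}z(Q\cup Q')$ are uniformly bi-Lipschitz images of a fixed polygon. So (Q2) and the Poincar\'e-Sobolev inequality hold on them uniformly. The same is true for the union of two adjacent roots, and for a root together with its mirror image.

Let $R$ have interval $I$ and let $0\le\delta\le|I|/2$. The Poisson formula in $\{|Y|<1-\delta\}$, evaluated at the midpoint of the lower edge of $R$, gives $\int_I\re z'(X+\ii(1-\delta))\dd X\lesssim r_R$. Integrating~\eqref{pick} in $Y$ then yields
\begin{equation}\label{tree}
\sum_{Q\succeq R,\ k_Q=k}r_Q\lesssim(1+k-k_R)\,r_R.
\end{equation}
Since $h=\iint\re z'\dd X\dd Y$, Harnack's inequality and the Poisson bound give $h\asymp r_{\mathrm{root}}$, $h_{j+1}\asymp h_j$, and $\av{x_X}\lesssim h$. Also $y(X,1)\lesssim\sum r_Q$, summed over the boxes that meet $\{X\}\times[0,1]$. Hence $\av{y^2}^{1/2}\lesssim\sum_k2^{-k/2}(1+k)h\lesssim h$.

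\emph{Step 2: velocity.} Let $v=u-Ue_1$, and let $\nm\cdot_Q$ be the norm of $L^2(z(Q))$. After reflection, the vorticity and $u_2$ have mean zero on the doubled root. By Korn's inequality, the mean vorticities on $z(Q)$ and $z(Q')$ differ by $O(r_Q^{-1}\nm{\D u}_{Q\cup Q'})$. Summing along the chain of ancestors gives
\begin{equation}\label{chainu}
\nm{\nabla u}_Q\lesssim\sum_{R\preceq Q}\frac{r_Q}{r_R}\nm{\D u}_R\lesssim(1+k_Q)^2\sqrt{\mathsf e}.
\end{equation}
A second summation, now with the Poincar\'e-Sobolev inequality, gives
\begin{equation}\label{vbound}
\Big(r_Q^{-2}\int_{z(Q)}|v|^4\Big)^{1/4}\lesssim(1+k_Q)^3\sqrt{\mathsf e}.
\end{equation}
The bound on $U_{j+1}-U_j$ follows from Poincar\'e's inequality on two adjacent roots.

By the coarea formula, the mean flux of a vector field $f$ through the sections of the cell is $\int_{\Omega_j}f\cdot\nabla X$. This equals $1$ for $f=u$ and $h$ for $f=e_1$. Since $\nm{\nabla X}_Q\asymp2^{-k_Q}$, the bounds~\eqref{tree} and~\eqref{vbound} give $|1-Uh|\le\int_{\Omega_j}|v||\nabla X|\lesssim h\sqrt{\mathsf e}$. This completes~\eqref{c1}.

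\emph{Step 3: pressure.} The momentum equation is $\nabla\fp=\nabla\cdot G$ with $G=2\D u-\rho\,v\otimes u$. The same chain argument, with the Ne\v{c}as inequality, gives
\begin{equation}\label{chainp}
\nm{\fp-p_j}_Q\lesssim\sum_{R\preceq Q}\frac{r_Q}{r_R}\nm G_R,\qquad \nm{|v||u|}_R\lesssim r_R(1+k_R)^6\sqrt{\mathsf e}\,(|U|+\sqrt{\mathsf e}).
\end{equation}
By~\eqref{c1} we have $\rho h\sqrt{\mathsf e}(|U|+\sqrt{\mathsf e})\lesssim n$, and by Cauchy-Schwarz $\sum_{k_R=k}\nm{\D u}_R\le2^{k/2}\sqrt{\mathsf e}$. Put $\Lambda=|\fp-p_j|+|\nabla u|+\rho|v||u|$. Using~\eqref{tree}, we find $\sum_{k_Q=k}\nm\Lambda_Q\lesssim2^{k/2}n$. Multiplying by $2^{-k}$, or by $2^{-k}(1+k)^3\sqrt{\mathsf e}$, and summing over $k$ gives
\begin{equation}\label{weighted}
\int_{\Omega_j}\Lambda|\nabla X|\lesssim n,\qquad \int_{\Omega_j}\Lambda|v||\nabla X|\lesssim n\sqrt{\mathsf e}.
\end{equation}

\emph{Step 4: momentum and energy.} Averaging the definition of $\Pi$ shows that
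\[
M=\int_{\Omega_j}\big(\rho u_1u+\fp e_1-2(\D u)e_1\big)\cdot\nabla X.
\]
Now~\eqref{c2} follows from~\eqref{weighted}. Similarly,
\[
\av\cB-UM+\tfrac12\rho U^2=\int_{\Omega_j}\Big(\frac\rho2|v|^2u+\fp v-2(\D u)v\Big)\cdot\nabla X=p_j(1-Uh)+O(n\sqrt{\mathsf e}).
\]
Inserting~\eqref{c2} gives~\eqref{c3}. On the other hand, \eqref{c1} and~\eqref{c2} give $|p_j(1-Uh)|\lesssim\sqrt{\mathsf e}(|M|+\rho|U|+n)$. Young's inequality and $\rho\mathsf e\le n\sqrt{\mathsf e}$ then give~\eqref{c4}.

\emph{Step 5: the surface condition.} The tensor $G-\fp I$ is divergence free, and its traction on $\Gamma$ is $\pd_s\bt-gy\bn$. Test this with a real function $\chi\in C^1_c((j,j+1)\times(0,2))$ of $w$, normalized by $\nm\chi_{C^1}\le1$. Using~\eqref{weighted} and $\bn\dd s=\ii\dd z$, we obtain
\[
|p_j|\Big|\int_\Gamma\chi\dd z\Big|\lesssim n+\Big|\int_\Gamma\bt\dd\chi\Big|+g\Big|\int_\Gamma\chi y\dd x\Big|+g\Big|\int_\Gamma y^2\dd\chi\Big|\lesssim n+1+ghH.
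\]
It remains to find $\chi$ with $|\int_\Gamma\chi\dd z|\gtrsim h$. Suppose that this fails along a sequence of maps. The functions $z'/h$ form a normal family, are bounded below on the root, and are uniformly integrable on the cell by~\eqref{tree}. By Green's formula, a limit $f\ne0$ satisfies $\iint f\,\pd_{\bar w}\chi\dd X\dd Y=0$ for every $\chi$. So its extension by zero to $\{Y>1\}$ is holomorphic, which is absurd. This proves~\eqref{c5}.
\end{proof}

To control $H_j$ we use the identity
\begin{equation}\label{inertia}
u\otimes u=\cof\nabla^2(\varphi^2/2)-\varphi\cof\nabla^2\varphi,\qquad \varphi=\psi-1,
\end{equation}
which is related to the known first integral of the steady equations~\cite{SHG}. The first tensor on the right is divergence free. It has zero traction on $\Gamma$, because $\nabla(\varphi^2)$ vanishes there. The trace-free part of the second tensor has norm $|\varphi||\D u|$.

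We also use that if $(x,y)\in\Omega$ is joined to $(x',y)\in\Gamma$ by a horizontal segment in $\overline\Omega$, then the rectangle between this segment and the bed lies in $\overline\Omega$. Integrating $\psi_{xy}=\pd_1u_1$ over the rectangle gives
\begin{equation}\label{rectangle}
|\varphi(x,y)|\le\big(E\,y\,|x-x'|\big)^{1/2}.
\end{equation}

\begin{lem}[Height bounds]\label{tower}
Let $\tilde{\mathsf e}_j=\mathsf e_{j-1}+\mathsf e_j+\mathsf e_{j+1}$.
\begin{enumerate}
\item If $\rho h_j(\tilde{\mathsf e}_jE)^{1/2}$ is below an absolute constant, then $H_j\lesssim h_j(1+\tilde{\mathsf e}_j)$.
\item In all cases, $H_j$ is bounded in terms of $\rho$, $g$, and upper bounds for $E$ and $h_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y_0=\max\{h_{j-1},h_{j+1}\}\asymp h_j$. We may assume $H_j>2y_0$. Take the maximal arc of $\Gamma\cap\{y>y_0\}$ through a highest point of $\overline{\Omega_j}$, and let $H\ge H_j$ be its greatest height. Each neighboring cell has a surface point with $y\le y_0$, so the arc lies in $\{j-1\le X\le j+2\}$. By~\eqref{c1}, it projects to an interval $I=[x_0,x_1]$ with $|I|\lesssim h_j$.

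Let $\mathcal T$ be the region between the arc and its chord. The sections through the endpoints of the arc lie in $\{y\le y_0\}$, so $\mathcal T$ is contained in the three cells. With $\mathcal A=\int_I\zeta$, estimate~\eqref{rectangle} gives $|\varphi|\le(E\mathcal A)^{1/2}$ in $\mathcal T$.

Choose a smooth function $b(y)$ with $b=0$ for $y\le y_0$, $b'=1$ for $y\ge2y_0$, $0\le b'\le1$, and $|b''|\lesssim1/y_0$. The field $\Xi=(-(x-x_0)b',b)$ is divergence free, vanishes on the chord, and has $|\nabla\Xi|\lesssim1$ in $\mathcal T$. Testing the momentum equation with $\Xi$ and using~\eqref{inertia} gives
\[
g\int_{\mathcal T}b+\int_{\mathrm{arc}}\bt\cdot\pd_s\Xi\dd s\lesssim\int_{\mathcal T}(1+\rho|\varphi|)|\D u|.
\]
On the arc, $\bt\cdot\pd_s\Xi=b'-2b'\cos^2\theta-(x-x_0)b''\sin\theta\cos\theta\ge b'-C\cos\theta$, and $\cos\theta\dd s=\mathrm dx$. Hence
\[
H+g\int_I(\zeta-2y_0)_+^2\lesssim h_j+(\tilde{\mathsf e}_j\mathcal A)^{1/2}+\rho(\tilde{\mathsf e}_jE)^{1/2}\mathcal A.
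\]
The first item follows from $\mathcal A\lesssim h_jH$. The second follows from $\mathcal A\le2y_0|I|+|I|^{1/2}\nm{(\zeta-2y_0)_+}_{L^2(I)}$.
\end{proof}

\subsection{Strong jumps are not graphs}

The total dissipation of a jump can be of order $1/\rho$. The next proof shows that only a bounded part of it occurs after the depth has reached one. It uses a recursion of Saint-Venant type, as in~\cite{LS}.

\begin{thm}[Nonexistence of strong graphical jumps]\label{nograph}
There are absolute constants $\Pi_0$ and $\delta_0>0$ such that if $\rho,g\in(0,\delta_0]$, then $\Pi_\star<\Pi_0$ and no jump with $\Pi=\Pi_0$ has $\Theta\le\pi/2$.
\end{thm}

\begin{proof}
By~\eqref{c2} and~\eqref{c5}, there is an absolute $C_0$ such that
\begin{equation}\label{force}
\Pi-1\le M_j\le\rho|U_j|+C_0(1+n_j+gh_jH_j).
\end{equation}
Set $\Pi_0=4C_0+3$ and assume that $\rho,g\le1$. Then $P_0(1)<\Pi_0$, so $d_-<1<d_+$. Suppose that there is a jump as in the statement. Let $j_0$ be the least index with $h_{j_0}>1$, and let $E_j=\sum_{i\ge j}\mathsf e_i$. All constants below are absolute.

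Lemma~\ref{classification} gives $\rho\sqrt E\lesssim\sqrt\rho$. So for $j<j_0$ we have $|M_j|\lesssim1$ and $n_j\lesssim\sqrt{\mathsf e_j}$. Since $\cB>0$, we have $E_{j+1}\le\av\cB_j$, and~\eqref{c4} gives $E_{j+1}\lesssim1+|U_j|+(E_j-E_{j+1})$. Thus, for some absolute $\lambda\in(0,1)$,
\[
E_{j+1}\le\lambda E_j+1+|U_j|,\qquad |U_{j+1}|\ge|U_j|-C\sqrt{E_j}\qquad(j<j_0).
\]
Put $\lambda'=(1+\lambda)/2$ and $Z_j=E_j-|U_j|/(1-\lambda')$. Young's inequality gives $Z_{j+1}\le\lambda'Z_j+C$ for $j<j_0$. The sequence $Z_j$ is bounded, so iterating from $-\infty$ yields $Z_{j_0}\le C$. By~\eqref{c1}, $|U_{j_0}|\lesssim1+\sqrt{E_{j_0}}$. We conclude that $E_{j_0}\le C_1$ for an absolute $C_1$.

There is therefore an index $j\in(j_0,j_0+C_1+1]$ with $\mathsf e_j\le1$. For this index $\tilde{\mathsf e}_j\le C_1$, $h_j\asymp1$, and $|U_j|\lesssim1$. If $\rho$ is small, the first item of Lemma~\ref{tower} gives $H_j\lesssim1$. If $\delta_0$ is small enough, we then have $\rho|U_j|\le1$, $n_j\le2$, and $gh_jH_j\le1$. Now~\eqref{force} gives $\Pi_0\le4C_0+2$, a contradiction.
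\end{proof}

\subsection{Compactness up to vertical tangents}

\begin{thm}[Uniform bounds for graphs]\label{compact}
For all $\rho,g>0$ and $\Pi_0>\Pi_\star$ there is $K$ such that every level solution with $\Theta\le\pi/2$ and $\Pi\le\Pi_0$ has $\sz\Phi<K$.
\end{thm}

\begin{proof}
Constants now depend on $\rho$, $g$, and $\Pi_0$. By Lemma~\ref{classification}, $E\lesssim1$ and $0<\cB\lesssim1$.

\emph{Step 1: bounds at the scale of a cell.} Suppose that $h_j\ge1$ and $\mathsf e_j\le1$. Then $|U_j|\lesssim1$ and $M_j\ge gh_j^2/2-1$. So~\eqref{c2} gives $p_j\ge gh_j/2-C$, while~\eqref{c3} gives $p_j\le C(1+h_j\mathsf e_j)$. Hence $h_j\lesssim1$ whenever $\mathsf e_j$ is below a fixed constant. Only boundedly many cells fail this condition, and $h_{j+1}\asymp h_j$, so $h_j\lesssim1$ for all $j$. Using in turn \eqref{c4}, \eqref{c1}, \eqref{c2}, and Lemma~\ref{tower}, we get
\[
|U_j|\lesssim1,\qquad h_j\asymp1,\qquad |p_j|\lesssim1,\qquad H_j\lesssim1.
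\]
By~\eqref{tree}, each cell contains a section of bounded length. Since $x$ increases with $X$, the sets $\Omega_j$ have bounded diameter.

Next we show that $|\varphi|\lesssim1$. By~\eqref{vbound} this holds on the images of the roots, and by Harnack's inequality these cover a strip $\{0<y<c\}$. Let $(x,y)\in\Omega$ with $y\ge c$. If the segment from $(x-1,y)$ to $(x,y)$ meets $\Gamma$, we use~\eqref{rectangle}. Otherwise $[x-1,x]\times[0,y]\subset\overline\Omega$. Korn's inequality on this rectangle, together with the bound on its lower part, then bounds $\psi$ in $H^2$ and hence uniformly.

\emph{Step 2: an $H^{1/2}$ bound for the angle.} By~\eqref{inertia}, the tensor $T=\Sigma-gyI+\rho\varphi\cof\nabla^2\varphi$ is divergence free. So there is a map $V_0:\Omega\to\C$ with $\pd_xV_0=Te_2$ and $\pd_yV_0=-Te_1$. On $\Gamma$ it satisfies $\pd_sV_0=T\bn=\pd_s\bt-\ii gy\bt$. After adding a constant, the Lipschitz map
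\[
V=V_0+\ii g\int_0^x\zeta-\frac g2y^2
\]
therefore equals $e^{\ii\theta}$ on $\Gamma$. Multiples of the identity in $T$ do not contribute to $\pd_{\bar z}V_0$. Since $\varphi$ and $\zeta$ are bounded, it follows that
\[
|\pd_{\bar z}V|\lesssim1+|\D u|.
\]
By conformal invariance, $\pd_{\bar w}V$ is bounded in $L^2(\mathrm dX\dd Y)$ on each cell. By~\eqref{weighted}, $\nabla_wV$ is bounded in $L^1$ on each cell. As $|V|=1$ on the top edge, the Sobolev inequality bounds $V$ in $L^2$.

Let $\chi(w)$ be a fixed cutoff that vanishes near the bed and equals one on $[j-1,j+2]\times[\frac12,1]$. Integrating the Jacobian $|\pd_wV|^2-|\pd_{\bar w}V|^2$ by parts gives
\[
\iint\chi^2|\nabla_wV|^2\lesssim1+\Big|\int_\Gamma\chi^2\dd\theta\Big|+\iint\chi|\nabla_w\chi||V||\nabla_wV|.
\]
The boundary term equals $|\int_\Gamma\theta\dd(\chi^2)|$, which is bounded because $|\theta|\le\pi/2$. Hence $\chi\nabla_wV$ is bounded in $L^2$. On $\Gamma$ the angle $\theta$ is a Lipschitz function of $V$, so it is locally bounded in $H^{1/2}$ as a function of $X$. Since $\theta$ is bounded and harmonic, $\nabla_w\theta$ and $z''/z'$ are bounded in $L^2$ on each cell.

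By Cauchy-Schwarz along a chain, the values of $\log z'$ on boxes $R\preceq Q$ now differ by $O((1+k_Q-k_R)^{1/2})$. In particular $r_Q/r_R\lesssim2^{-3(k_Q-k_R)/4}$. Each box has $2^k$ descendants $k$ generations later, so for any numbers $\ep_R$,
\[
\sum_Q\Big(\sum_{R\preceq Q}\frac{r_Q}{r_R}\ep_R\Big)^2\lesssim\sum_Q\sum_{R\preceq Q}2^{-5(k_Q-k_R)/4}\ep_R^2\lesssim\sum_R\ep_R^2.
\]
Applying this to~\eqref{chainu} and~\eqref{chainp}, we conclude that
\begin{equation}\label{Gbound}
\mathcal G=(\nabla_wu,\ z''/z',\ pz')\quad\text{is bounded in }L^2(\mathrm dX\dd Y)\text{ on each cell.}
\end{equation}

\emph{Step 3: rescaling.} Let $\lambda\ge1$ be the least power of two for which $\lambda^{-1}\mathcal G(\cdot/\lambda)$ has $C^{1,1/2}$ norm at most one on the intersection of every unit disc with the dilated strip. By Step 1, it suffices to bound $\lambda$. Suppose that $\lambda\to\infty$ along a sequence of solutions. By minimality there are points $w_0$ in the strip such that $\lambda^{-1}\mathcal G(w_0+\cdot/\lambda)$ has $C^{1,1/2}$ norm bounded below on the unit disc about the origin.

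The functions $u$ and $\log z'$ are bounded in $H^1$ on cells and have Lipschitz constant $O(\lambda)$. Comparing their means on dyadic discs gives $|u|+|\log z'|\lesssim1+\sqrt{\log\lambda}$. Dilate the variable $w$ about $w_0$ by $\lambda$. Divide physical lengths by $r=|z'(w_0)|/\lambda$, multiply $p$ by $r$, and leave $u$ unchanged. The rescaled flows solve the same equations with $(\rho,g)$ replaced by $(r\rho,r^2g)$, and $r(1+\sup|u|)\to0$.

After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item[(a)] The rescaled distance from the origin to the surface tends to infinity. In this case we reflect the flow across the bed, with $\fp$ even.
\item[(b)] This distance and $u(w_0)$ both converge.
\item[(c)] This distance converges and $|u(w_0)|\to\infty$.
\end{enumerate}
Let $v$ be the limit of $u$ in case (b), and of $u-u(w_0)$ in the other cases. With the limits of $p$ and $z$, it solves the Stokes equations over a plane or a half-plane of the variable $w$. By~\eqref{Gbound}, the limiting $\mathcal G$ is square integrable.

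In case (c), $e^{\ii\theta}$ is parallel to $u$ on the surface, while $u-u(w_0)$ is locally bounded in $C^{2,1/2}$. So $\theta$ tends to a constant in $C^{2,1/2}_{\mathrm{loc}}$ on the surface. Being bounded and harmonic, it does so up to the boundary in the half-plane. In particular the traction $\pd_s\bt$ tends to zero in $C^{1,1/2}_{\mathrm{loc}}$. In case (b) the limiting traction is normal and $v$ is tangent. Thus in every case $\Sigma\bn\cdot v=0$ on the boundary, if there is one.

\emph{Step 4: the limit is trivial.} Let $\ep_k$ be the $L^2$ norm of the limiting $\mathcal G$ on the dyadic annulus of radius $2^k$, centered on the boundary in the half-plane cases. Then $\sum\ep_k^2<\infty$. By Poincar\'e's inequality, the means of $|v|^2$ and $|\log z'|^2$ on this annulus are $O(k)$. Test the Stokes equations with $\chi_kv$, where $\chi_k(w)$ cuts off across the annulus. This gives
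\[
\int\chi_k|\D v|^2\lesssim\ep_k\sqrt k.
\]
The right side tends to zero along a subsequence, so $\D v=0$. Thus $\nabla v$ and $p$ are constant, and $|\nabla_wv|$ and $|pz'|$ are constant multiples of $|z'|$. By Jensen's inequality on the annuli, $z'\notin L^2$. So these multiples vanish. In case (b) the stress condition now shows that $\theta$ is constant on the boundary. In all cases the bounded harmonic function $\theta$ is therefore constant, and the limiting $\mathcal G$ is zero.

Finally, the rescaled functions $\mathcal G$ converge in $C^{1,1/2}_{\mathrm{loc}}$. In case (a) this follows from interior estimates for the Stokes equations. In case (b) it follows from Proposition~\ref{elliptic}. In case (c) it follows from the Schauder estimates for the Stokes equations with prescribed traction, since the force, the traction, and the lower order norms all tend to zero. This contradicts the choice of $w_0$.
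\end{proof}

\section{Nonlinear Analysis}\label{S4}

Fix $\rho,g>0$ and $\Pi_0>\Pi_\star$, and let $K$ be given by Theorem~\ref{compact}. Constants may depend on these numbers. Until Section~\ref{conclusions} we consider solutions satisfying
\begin{equation}\label{class}
\alpha=0,\qquad \sz\Phi\le K,\qquad |m|\le1,\qquad \kappa>0\text{ small}.
\end{equation}

\subsection{Analysis near the critical depth}

We first derive a differential equation for the local depth. Its error is relative to the size of the solution at the same point, however large the solution is elsewhere.

\begin{prop}[Pointwise reduction]\label{reduction}
Let $J=\Pi-P_\kappa(\fh)$. For each $\ep>0$ there are $\delta,C>0$ such that the following holds for solutions satisfying~\eqref{class} with $\kappa\le\delta$. At every $X$ with $\Pi(X)\le\Pi_\star+\delta$ we have $|\fh-d_\star|\le\ep$ and
\begin{equation}\label{reduced}
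\nm{\Phi-\Phi_{\fh(X)}}_X\le C\big(|J|+\kappa|\fh-d|\big),\qquad \Big|c_\star\frac{\mathrm d\fh}{\mathrm d\xi}-J\Big|\le\ep|J|+C\kappa|\fh-d|.
\end{equation}
\end{prop}

\begin{proof}
Suppose that solutions $\Phi^n$ violate the claim at $X=0$ with $\delta=1/n$ and $C=n$. By Lemma~\ref{classification}, the only level solution with $\Pi\le\Pi_\star$ is $\Phi_\star$. So $\Phi^n\to\Phi_\star$ in $C^\infty_{\mathrm{loc}}$, and for large $n$ it is one of the inequalities~\eqref{reduced} that fails. Put
\[
W_n=\Phi^n-\Phi_{\fh_n(0)},\qquad N_n=\sup_Xe^{-\lambda_0|X|}\nm{W_n}_X,\qquad f_n=\kappa_n|\fh_n(0)-d_n|.
\]
Then $0<N_n\to0$. Both left sides in~\eqref{reduced} are $O(N_n)$, so $f_n=o(N_n)$. The film $\Phi_{\fh_n(0)}$ solves the same equations as $\Phi^n$, except for an error of size $f_n$ in~\eqref{bed}.

Choose $X_n$ with $e^{-\lambda_0|X_n|}\nm{W_n}_{X_n}\ge N_n/2$. Since $W_n$ is bounded, $e^{\lambda_0|X_n|}\lesssim1/N_n$. By~\eqref{balance},
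\[
|\Pi_n(X_n)-\Pi_n(0)|\lesssim f_n|X_n|+\kappa_nN_ne^{\lambda_0|X_n|}\lesssim N_n(1+|\log N_n|)+\kappa_n\to0.
\]
Hence the translates $\Phi^n(\cdot+X_n)$ also converge to $\Phi_\star$. The functions $\widetilde W_n=W_n(\cdot+X_n)/\nm{W_n}_{X_n}$ satisfy
\[
\nm{\widetilde W_n}_0=1,\qquad \nm{\widetilde W_n}_X\le2e^{\lambda_0(|X+X_n|-|X_n|)},\qquad L_\star\widetilde W_n\to0\text{ locally}.
\]
By the Schauder estimates, a subsequence converges in each norm $\nm\cdot_X$ to a nonzero limit. By Proposition~\ref{critical}, the limit is a polynomial. If $|X_n|\to\infty$, it would decay exponentially at one end, which is impossible.

So $X_n$ is bounded, and a subsequence of $W_n/N_n$ converges to a nonzero solution as in Proposition~\ref{critical}. The choice of the comparison film gives $\eta_0=0$, so $\eta_1\ne0$. At $X=0$, both $J_n/N_n$ and $c_\star N_n^{-1}\,\mathrm d\fh_n/\mathrm d\xi$ tend to $c_\star\eta_1$. Thus both inequalities~\eqref{reduced} hold for large $n$, a contradiction.
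\end{proof}

Recalling~\eqref{constants}, we introduce the scaled variables
\begin{equation}
\xi=\sqrt{c_\star/\kappa}\;t,\qquad \fh-d=\omega\sqrt\kappa\,A,\qquad \Pi-P_\kappa(d)=\tfrac32g\omega^2\kappa\,B.
\end{equation}
Near $d_\star$ we have $P_\kappa'(h)=3g(h-d_\star)+O(\kappa^2+|h-d_\star|^2)$. So~\eqref{balance} and Proposition~\ref{reduction} have the following consequence. For each $\ep>0$ there is $\delta>0$ such that, for small $\kappa$,
\begin{equation}\label{planar}
B'=-A,\qquad A'=B-2mA-A^2+\mathcal R,\qquad |\mathcal R|\le\ep(|A|+|B|+A^2)
\end{equation}
wherever $\Pi\le\Pi_\star+\delta$. Here primes denote derivatives in $t$. Since $|A|\lesssim\kappa^{-1/2}$ and $P_\kappa(d)=\Pi_\star+O(\kappa)$, this applies in particular wherever $B\le1+|A|$. With $\mathcal R=0$, system~\eqref{planar} is the normal form of a canard point, which also governs shallow water roll waves~\cite{Har}.

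\subsection{Analysis of the periodic solutions}

\begin{prop}[Nodal property, speed, and period]\label{nodal}
There is $m_0\in(\frac12,1)$ such that the following hold for small $\kappa$. Let $\Phi$ be a periodic solution satisfying~\eqref{class}, with $|m|\le m_0$, $B(0)=0$, and $A(0)\ne0$.
\begin{enumerate}
\item All zeros of $B$ are simple.
\item $|m|<m_0$.
\item If $B$ has exactly two zeros per period, then $C_\kappa^{-1}\le\ell\le C_\kappa$ for a constant $C_\kappa$ independent of the solution.
\end{enumerate}
\end{prop}

\begin{proof}
Near the origin,~\eqref{planar} gives $|A'|+|B'|\lesssim|A|+|B|$. So $(A,B)$ never vanishes, which is the first item. A periodic $B$ has a critical point, so both $A$ and $B$ have zeros. If the period were very small, then $|B|\le1$ throughout and $|A'|+|B'|\le C_\kappa(|A|+|B|)$, which would force $A=B=0$. This gives the lower bound on $\ell$.

For the second item, the symmetry $(t,A,m)\mapsto(-t,-A,-m)$ of~\eqref{planar} lets us assume $m>0$. Let $\mathcal Q=A^2+B^2-AB/2$. For $m\in[\frac12,1]$, its derivative along the linear part of~\eqref{planar} is at most $-\frac32A^2-\frac12B^2+|AB|$, which is negative definite. So there is an absolute $r_0\in(0,1)$ such that, for small $\ep$, $\mathcal Q$ strictly decreases wherever $0<\mathcal Q\le r_0^2$. Our periodic solution must have $\mathcal Q>r_0^2$ everywhere. The signs of $A$ at consecutive zeros of $B$ alternate, so at some zero we have $A>r_0$.

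Set $m_0=1-r_0/4$, take $\ep\le r_0/8$, and suppose that $m=m_0$. In the region $\{A\ge r_0,\ 0\le B\le A\}$,
\[
-A'\ge A\big((1-\ep)A+1-r_0/2-2\ep\big)>A=-B'.
\]
So this region is invariant backward in $t$, and $A$ grows exponentially in it. This contradicts periodicity and proves the second item.

It remains to bound the distance between consecutive zeros of $B$. Where $B\ne0$ and~\eqref{planar} holds, the ratio $Z=A/B$ satisfies
\[
Z'=1-2mZ+Z^2-BZ^2+\mathcal R/B,\qquad |\mathcal R/B|\le\ep(1+|Z|+|B|Z^2).
\]
Fix $b_0>0$ and $\ep$ small in terms of $1-m_0$. Then $Z'\ge\frac12(1-m_0)(1+Z^2)$ wherever $0\ne B\le b_0$. Hence intervals on which $0\ne B\le b_0$ have bounded length. Moreover,
\begin{equation}\label{nomin}
B''<0\quad\text{wherever }B'=0,\ B>0,\text{ and }\Pi\le\Pi_\star+\delta.
\end{equation}
So $B$ has no local minimum with value in $(0,b_0]$.

If the distance between zeros were unbounded for some fixed $\kappa$, there would thus be solutions with $B\ge b_0$ on arbitrarily long intervals. A limit of translates gives a solution satisfying~\eqref{class} with $B\ge b_0$ on $\R$. After a second such limit, we may assume that $B$ attains its infimum at $\xi=0$. Then $\fh(0)=d$, and $\Pi(0)>\Pi_\star+\delta$ by~\eqref{nomin}. By~\eqref{balance},
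\begin{equation}\label{minimum}
\int_0^\xi(d-\fh)\ge0\quad\text{for all }\xi>0.
\end{equation}
Suppose that this happens for a sequence $\kappa\to0$. In the limit we obtain a level solution with $\fh(0)=d_\star$ and $\Pi>\Pi_\star$, which satisfies~\eqref{minimum} with $d=d_\star$. It is not uniform, so it is a jump, and $\fh\to d_+>d_\star$ as $\xi\to\infty$. This contradicts~\eqref{minimum}.
\end{proof}

For $\beta>\pi/2$, let $\mathcal K$ be the set of zeros $(W,d,\ell,a)$ of the map $F_0$ from~\eqref{Fdef} such that
\begin{equation}\label{Kdef}
a\ge0,\qquad \sz\Phi\le K,\qquad |m|\le m_0,\qquad \Theta\le\beta,\qquad \max\Pi\le\Pi_0,
\end{equation}
and such that $\fb$ has exactly two zeros per period, both simple.

\begin{prop}[A compact set of roll waves]\label{Kcompact}
If $\beta-\pi/2$ and $\kappa$ are small, then $\mathcal K$ is compact, its only point with $a=0$ is $\mathfrak o$, and on $\mathcal K$ we have $\sz\Phi<K$ and $|m|<m_0$.
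\end{prop}

\begin{proof}
The claims about $a=0$ and $m$ follow from Theorem~\ref{hopf} and Propositions~\ref{neutral} and~\ref{nodal}. Suppose that $\sz\Phi=K$ at points of $\mathcal K$ along a sequence $(\beta,\kappa)\to(\pi/2,0)$. Translate so that the supremum defining $\sz\Phi$ is attained at $X=0$. The limit is a level solution with $\Theta\le\pi/2$, $\Pi\le\Pi_0$, and $\sz\Phi=K$. This contradicts Theorem~\ref{compact}.

Now fix $\beta$ and $\kappa$, and take a sequence in $\mathcal K$ with $a_n>0$. Note that $a_n=\fh_n(0)-d_n$. By Propositions~\ref{elliptic} and~\ref{nodal}, we may assume that $\Phi^n$, $d_n$, $\ell_n$, and $a_n$ converge. If $\lim a_n>0$, then $W_n$ converges, and the limiting $\fb$ has simple zeros by Proposition~\ref{nodal}.

If $a_n\to0$, then $(A,B)=O(a_n)$ at $X=0$, with constants depending on $\kappa$. Since the period is bounded,~\eqref{planar} gives the same bound everywhere. The first inequality of~\eqref{reduced} then shows that $W_n$ is bounded. By the Schauder estimates a subsequence converges, and the limiting $\fb$ has simple zeros by Theorem~\ref{hopf}. In both cases $\fb_n$ converges in $C^1$, so the limit has exactly two zeros per period and lies in $\mathcal K$.
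\end{proof}

\subsection{Conclusions}\label{conclusions}

We now follow the branch that starts at $\mathfrak o$, and at the same time restore the friction.

\begin{prop}[Continuation]\label{continuation}
Let $\beta-\pi/2>0$ and $\kappa>0$ be small, and let $\mathcal V$ be any neighborhood of $\mathcal K$. For all sufficiently small $\alpha\ge0$, there is a compact connected set of zeros of $F_\alpha$ in $\mathcal V$ that contains a point with $a=0$ and a point with $\Theta=\beta$ or $\max\Pi=\Pi_0$. The corresponding solutions are embedded and satisfy $\sz\Phi\le K$, $|m|\le m_0$, and $\Theta\le\beta$.
\end{prop}

\begin{proof}
Cover $\mathcal K$ by finitely many small open balls with union $\mathcal N\subset\mathcal V$. By Proposition~\ref{Kcompact}, we may arrange that on $\overline{\mathcal N}$ we have $\sz\Phi<K$ and $|m|<m_0$, and that $\fb$ has exactly two zeros per period, both simple. By (Q3), we may also arrange that $F_\alpha$ is proper on $\overline{\mathcal N}$, jointly with $\alpha$ in a small closed interval about zero. Let
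\[
\mathcal O=\mathcal N\cap\{a>0,\ \Theta<\beta,\ \max\Pi<\Pi_0\}.
\]
Every zero of $F_0$ in $\overline{\mathcal O}$ belongs to $\mathcal K\subset\mathcal N$. By properness, if $\alpha$ and $f$ are small, then all solutions of $F_\alpha=f$ in $\overline{\mathcal O}$ lie in $\mathcal N$, and those with $a=0$ lie near $\mathfrak o$. By Theorem~\ref{hopf} and the implicit function theorem, there is exactly one solution with $a=0$. Near it the solutions form a curve parametrized by $a$, which enters $\mathcal O$ for $a>0$.

Take $f$ to be a regular value, so that $\{F_\alpha=f\}\cap\mathcal N$ is a one-dimensional manifold, and follow this curve into $\mathcal O$. The solution set in $\overline{\mathcal O}$ is compact, and the curve can return to its starting point only from the side $a<0$. So it has a first later point on $\pd\mathcal O$, distinct from the starting point. This point lies in $\mathcal N$ and has $a>0$. Hence $\Theta=\beta$ or $\max\Pi=\Pi_0$ there.

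Let $f\to0$ through a sequence of regular values. By properness the resulting arcs lie in a fixed compact set. A subsequence converges in the Hausdorff metric, and its limit is the required connected set. Embeddedness follows from Lemma~\ref{embedded}.
\end{proof}

In both of the next two proofs we use the following observation. Suppose that $\mathcal K$ contains points with $\max\Pi=\Pi_0$ along a sequence $\kappa\to0$, and translate the maximum to $X=0$. By~\eqref{balance}, $\fh(0)=d\to d_\star$. Since $P_0(d_\star)<\Pi_0$, a limit of these solutions cannot be uniform. So it is a jump with $\Pi=\Pi_0$.

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $\Pi_0$ and $\delta_0$ from Theorem~\ref{nograph}. If $\beta-\pi/2$ and $\kappa$ are small, then $\max\Pi<\Pi_0$ on $\mathcal K$. Otherwise the observation, applied along a sequence $(\beta,\kappa)\to(\pi/2,0)$, would produce a jump with $\Pi=\Pi_0$ and $\Theta\le\pi/2$. Fix such a $\beta$ and apply Proposition~\ref{continuation} with $\mathcal V=\{\max\Pi<\Pi_0\}$. The resulting set contains a flat film and a solution with $\Theta=\beta$. We let $\mathscr C$ be its image under $(W,d,\ell,a)\mapsto(\Phi_d+aW,d,\ell)$. Smoothness is given by Proposition~\ref{elliptic}.
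\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Choose $\Pi_0$ so large that the roots of $P_0=\Pi_0$ satisfy $d_+/d_->N$. By the observation, if $\kappa$ is small, then every point of $\mathcal K$ with $\max\Pi=\Pi_0$ has $\max_\Gamma y>N\min_\Gamma y$. Now apply Proposition~\ref{continuation} with
\[
\mathcal V=\{\max\Pi<\Pi_0\}\cup\{\max\nolimits_\Gamma y>N\min\nolimits_\Gamma y\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\kappa_n,\alpha_n\to0$ be parameters to which Theorem~\ref{T1} applies. By connectedness, each family contains a solution with $\Theta=\beta'$, and these solutions satisfy $\sz\Phi\le K$ and $|m|\le m_0$. Translate them so that $|\theta(\ii)|=\beta'$. A subsequence converges to a level solution with $\Theta=\beta'$. It is embedded by Lemma~\ref{embedded}. Since it is not uniform, it is a jump by Lemma~\ref{classification}.
\end{proof}

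\end{document}
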